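\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{question}{Question}

\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Differentiability of Liouville curves]{Differentiability of Liouville curves for analytic twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a Baire generic rotation number, every essential invariant curve of a real analytic symplectic twist map is of class $C^1$ and the dynamics on it is minimal.
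\end{abstract}

\maketitle

Let $\T=\R/\Z$ and let $\A=\T\times\R$, with coordinates $(x,r)$. A diffeomorphism $g$ of $\A$ isotopic to the identity is a \emph{twist map} if, for a lift $\tilde g$ and for each $x$, the first coordinate of $\tilde g(x,r)$ is a diffeomorphism of $\R$ as a function of $r$. It is \emph{symplectic} if it preserves $dx\wedge dr$. A simple closed curve is \emph{essential} if it is not contractible. An essential invariant curve is \emph{irrational} if its rotation number is.

By a theorem of Birkhoff, the essential invariant curves of a symplectic twist map are Lipschitz graphs over $\T$ (see \cite{herman}). Arnaud \cite{arnaud1} proved that they are $C^1$ at the points of a set of full measure. This is far from the smoothness of the curves produced by KAM theory, and it is too weak for Denjoy's theorem to apply. The following questions ask what can happen in between. They were posed in every class of regularity, the real analytic one included.

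\begin{question}[Mather, {\cite[Problems 3.1.1 and 3.1.3]{problems}}]
Can an irrational curve of a symplectic twist map fail to be $C^1$? Can the dynamics on it fail to be minimal?
\end{question}

\begin{question}[Arnaud \cite{arnaud3}; Fayad and Krikorian {\cite[Question 26]{FK}}]
Can such a curve fail to be $C^1$ while the dynamics on it is minimal?
\end{question}

The answers obtained so far are positive. Herman \cite{herman} constructed $C^{3-\eps}$ maps with an invariant curve that has wandering intervals. Arnaud \cite{arnaud2,arnaud3} constructed $C^1$ and then $C^2$ maps for which such a curve is also non-differentiable. Avila and Fayad \cite{AF} answered Question 2 in class $C^1$. These examples exist for every irrational rotation number. Recently Wang \cite{wang1,wang2} answered both parts of Question 1 in class $C^\infty$, for a family of rotation numbers that includes Liouville numbers. He lists the real analytic case as open.

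We prove that in the real analytic class all these questions have a negative answer for a generic rotation number.

\begin{theo}\label{main}
There is a sequence $\eps_q>0$ with the following property. Let $\cL$ be the dense $G_\delta$ set of irrational numbers $\alpha$ such that $|\alpha-p/q|<\eps_q$ for infinitely many reduced fractions $p/q$. Let $\Gamma$ be an essential invariant curve of a real analytic symplectic twist map $g$, with rotation number in $\cL$. Then $\Gamma$ is a $C^1$ graph and the restriction of $g$ to $\Gamma$ is minimal.
\end{theo}

The examples quoted above come from circle homeomorphisms $f$ that are less regular than $f+f^{-1}$. In those terms the result reads as follows.

\begin{coro}\label{circle}
Let $f$ be a lift of an orientation preserving circle homeomorphism with rotation number in $\cL$. If $f+f^{-1}$ is real analytic, then $f$ is the lift of a minimal $C^1$ diffeomorphism.
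\end{coro}

The set $\cL$ does not depend on the map, and the map need not be close to integrable. The role of arithmetic is the reverse of its role in KAM theory, since here good rational approximation forces regularity. In particular, an analytic example cannot be built by letting rational rotation numbers converge sufficiently fast. The examples of \cite{herman,arnaud3,AF} show that Theorem \ref{main} fails in low regularity. It also fails without preservation of area: analytic dissipative twist maps have invariant graphs that are not $C^1$, with any irrational rotation number \cite[Proposition 6.3]{KMW}.

Theorem \ref{main} does not settle the analytic case for every rotation number. The sequence $\eps_q$ comes from a compactness argument and is not explicit, and we prove nothing for Diophantine rotation numbers.

The proof rests on one observation. The imaginary part of a complex orbit solves a real three-term recurrence, so it obeys the maximum principle that underlies Aubry's crossing lemma (see \cite{bangert}). We use this to parametrize arcs of invariant curves by functions with values in the upper half-plane. Bounding distortion by means of such functions is a classical idea in one-dimensional dynamics (see \cite{MS}), where the model for our statement is Yoccoz's analytic Denjoy theorem \cite{yoccoz}. That analyticity restricts saddle connections goes back to Ushiki \cite{ushiki}.

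\bigskip

We first restate the problem in terms of generating functions. Let $g$ and $\Gamma$ be as in Theorem \ref{main}. After changing $r$ into $-r$ if necessary, $g$ has a real analytic generating function $S$ with $S_{12}<0$, where indices denote partial derivatives. This means that $\tilde g(x,r)=(x',r')$ if and only if $r=-S_1(x,x')$ and $r'=S_2(x,x')$. Since $g$ has an essential invariant curve, $S(x+1,x'+1)=S(x,x')$. The orbits of $\tilde g$ project to the solutions of
\begin{equation}\label{EL}
S_2(z_{n-1},z_n)+S_1(z_n,z_{n+1})=0 .
\end{equation}
Let $f:\R\to\R$ be the lift of the circle map induced on $\Gamma$. Then $\Gamma$ is the graph of $x\mapsto-S_1(x,f(x))$, so it is $C^1$ as soon as $f$ is. We write $B(x,\rho)$ for the open disc of center $x$ and radius $\rho$ in $\C$.

\begin{define}
Let $R\ge1$. A pair $(S,f)$ is \emph{$R$-analytic} if:
\begin{itemize}
\item $f$ is an increasing homeomorphism of $\R$ commuting with $x\mapsto x+1$, $|f(0)|\le R$, and the orbits of $f$ solve \eqref{EL};
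\item $S$ is holomorphic on $\Omega=\bigcup_{x\in\R}B(x,1/R)\times B(f(x),1/R)$, is real at real points, and satisfies $S(z+1,z'+1)=S(z,z')$;
\item on $\Omega$, the function $S$ and its second derivatives have modulus at most $R$, and $\re S_{12}\le-1/R$.
\end{itemize}
\end{define}

The pair defined by $g$ and $\Gamma$ is $R$-analytic for all large $R$. We use nothing else about it, so Theorem \ref{main} also holds for maps that are analytic only near $\Gamma$, such as billiard maps of analytic tables with positive curvature.

Let $(S,f)$ be $R$-analytic. Suppose that $z$ and $z'$ solve \eqref{EL} at the site $n$, and that at the sites $n-1$, $n$, $n+1$ both lie at distance less than $1/R$ from the same orbit of $f$. Integrating along the segment from $z$ to $z'$, we find that $d=z'-z$ satisfies
\begin{equation}\label{linear}
a_{n-1}d_{n-1}+a_nd_{n+1}=b_nd_n .
\end{equation}
Here $|b_n|\le2R$, and $a_n$ is the mean of $-S_{12}$ on the segment from $(z_n,z_{n+1})$ to $(z'_n,z'_{n+1})$. The coefficients are real, with $1/R\le a_n\le R$, in two cases: when $z$ and $z'$ are real, and when $z'=\bar z$.

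Applying \eqref{linear} to two nearby orbits of $f$ shows that $f$ and $f^{-1}$ are $2R^2$-Lipschitz. By the theorems of Ascoli and Montel, every sequence of $R$-analytic pairs therefore has a subsequence converging to an $R$-analytic pair.

For real $x$, the sets $\{y\in\R:(x,y)\in\Omega\}$ and $\{y\in\R:(y,x)\in\Omega\}$ are intervals. On them, $S_1(x,\cdot)$ and $S_2(\cdot,x)$ are strictly decreasing. Hence a real solution of \eqref{EL} is determined by two consecutive terms. Also, if two real solutions satisfy $z_n\le z'_n$ for all $n$, with equality at one site, then they coincide.

A \emph{Jacobi field} along an orbit $(x_n)$ of $f$ is a real solution $u$ of \eqref{linear} with the coefficients that correspond to $z=z'=(x_n)$. A positive Jacobi field satisfies $u_{n\pm1}\le2R^2u_n$. If $y_i<y_i'$ both tend to $x$, then a subsequence of
\begin{equation}\label{secant}
\left(\frac{f^n(y_i')-f^n(y_i)}{y_i'-y_i}\right)_{n\in\Z}
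\end{equation}
converges to a positive Jacobi field along the orbit of $x$.

For two Jacobi fields $u$ and $v$, the Wronskian $\omega=a_n(u_nv_{n+1}-u_{n+1}v_n)$ does not depend on $n$. If $u$ is positive, then
\[
\frac{v_{n+1}}{u_{n+1}}-\frac{v_n}{u_n}=\frac{\omega}{a_nu_nu_{n+1}} .
\]
Suppose that $u$ is bounded along a sequence tending to $+\infty$ and along a sequence tending to $-\infty$. Then the series of the right hand sides diverges at both ends unless $\omega=0$, so $v/u$ changes sign unless it is constant. We obtain the following criterion, a form of the coincidence of the Green bundles (compare \cite{arnaud1} and \cite[Theorem 2]{wang2}).

\smallskip
\noindent$(\ast)$\ \emph{If a positive Jacobi field $u$ has $\liminf_{n\to+\infty}u_n<\infty$ and $\liminf_{n\to-\infty}u_n<\infty$, then every positive Jacobi field along the same orbit is a multiple of $u$.}
\smallskip

Theorem \ref{main} will follow from a Denjoy inequality whose constant does not depend on $q$.

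\begin{theo}\label{denjoy}
For all integers $R,q\ge1$ there is $\eps(R,q)>0$ with the following property. Let $(S,f)$ be $R$-analytic, and suppose that the rotation number $\alpha$ of $f$ satisfies $0<|\alpha-p/q|<\eps(R,q)$ for some $p$ prime to $q$. Then every positive Jacobi field along an orbit of $f$ satisfies
\[
e^{-22R}\le u_q/u_0\le e^{22R}.
\]
\end{theo}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{circle}]
Let $\eps_q$ be the minimum of $1$ and of the numbers $\eps(R,q)$, $1\le R\le q$. Let $(S,f)$ be $R$-analytic with $R$ an integer, and with rotation number in $\cL$. Theorem \ref{denjoy} applies for infinitely many $q$. Using it at $x$ and at $f^{-q}(x)$, we see that every positive Jacobi field along the orbit of $x$ satisfies $u_{\pm q}\le e^{22R}u_0$ for these $q$. By $(\ast)$ there is only one such field with $u_0=1$. Hence the quotient $(f(y')-f(y))/(y'-y)$ has a positive limit when $y<y'$ both tend to $x$. Since this holds at every $x$, the map $f$ is a $C^1$ diffeomorphism.

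Now $(Df^n(x))_n$ is a positive Jacobi field, so $Df^q\ge e^{-22R}$ everywhere, for infinitely many $q$. The lengths of the iterates of an interval therefore cannot tend to $0$. So there is no wandering interval, and the circle map is minimal by Poincar\'e's classification. This proves Theorem \ref{main}.

For Corollary \ref{circle}, the periodic function $f+f^{-1}-2\,\id$ has mean zero, so it has a periodic primitive $\Phi$. Put $S(x,x')=\frac12(x'-x)^2+\Phi(x')$. Then $(S,f)$ is $R$-analytic for large $R$, and the argument above applies.
\end{proof}

To prove Theorem \ref{denjoy} we study the pairs that arise as limits when $\alpha$ decreases to $p/q$.

\begin{define}
Let $p/q$ be a reduced fraction. An $R$-analytic pair is \emph{of type $p/q$} if the map $G=f^q-p$ satisfies $G\ge\id$ and has a fixed point. An \emph{arc} is a connected component of $\{G>\id\}$.
\end{define}

An arc $I=(x^-,x^+)$ is bounded, its endpoints are fixed by $G$, and $G$ moves its points from $x^-$ to $x^+$. A \emph{fundamental domain} is an interval $J=[x,G(x)]$ with $x\in I$. The sets $f^n(I)+m$, for $n,m\in\Z$, are arcs. Such a set equals $I$ only if $np/q+m=0$, that is, only if $f^n+m$ is a power of $G$. So the intervals $f^n(J)+m$ have disjoint interiors, and
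\begin{equation}\label{length}
\sum_{n\in\Z}|f^n(J)|\le1 .
\end{equation}

Let $x$ be a fixed point of $G$. The shift by $q$ acts on the Jacobi fields along its orbit and preserves the Wronskian. Hence $u_{n+q}+u_{n-q}=\tau u_n$ for all these fields, where $\tau$ is the trace of the shift. There is a positive field, and a positive sequence on $\Z$ cannot be strictly concave, so $\tau\ge2$. We define $\lambda(x)\in(0,1]$ by $\tau=\lambda(x)+\lambda(x)^{-1}$.

The main estimate is the next lemma.

\begin{lemma}\label{distortion}
Let $(S,f)$ be $R$-analytic of type $p/q$, and let $J$ be a fundamental domain of an arc. For every $k\in\Z$, the map $f^k$ is analytic near $J$, and the total variation of $\log Df^k$ on $J$ is at most $21R$.
\end{lemma}

We also need to describe the ends of an arc. In the parabolic case, the existence of analytic stable curves goes back to Fontich \cite{fontich}, see also \cite{CF}. We prove the form that we use at the end of the paper.

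\begin{lemma}\label{ends}
Let $I=(x^-,x^+)$ be an arc and $\lambda=\lambda(x^+)$. For some $0<\delta<|I|$ and $0<\beta<1$, put
\[
\cO=\begin{cases}B(x^+,\delta)&\text{if }\lambda<1,\\ \{z:0<|z-x^+|<\delta,\ |\arg(x^+-z)|<\beta\}&\text{if }\lambda=1.\end{cases}
\]
If $\delta$ and $\beta$ are suitably chosen, there is a holomorphic function $\xi$ on $\cO$, real at real points, such that:
\begin{itemize}
\item[(i)] $\xi=f$ on $\cO\cap I$, $\re\xi'>0$ on $\cO$, and $\xi(z)\to f(x^+)$ as $z\to x^+$;
\item[(ii)] $G$ is analytic on $\cO\cap I$, and $DG(x)\to\lambda$ as $x$ increases to $x^+$;
\item[(iii)] for each real $z_0\in\cO$ there is a real sequence $(z_n)_{n\ge0}$ with $z_1=\xi(z_0)$ that solves \eqref{EL} for $n\ge1$. It satisfies $z_n-f^n(x^+)\to0$ as $n\to\infty$, and $\sup_n|z_n-f^n(x^+)|$ tends to $0$ as $z_0\to x^+$.
\end{itemize}
\end{lemma}

Replacing $S(x,x')$ by $S(-x',-x)$ and $f(x)$ by $-f^{-1}(-x)$ exchanges the two ends of an arc. So the same statement holds at $x^-$, with $f^{-1}$ and $G^{-1}$ in place of $f$ and $G$. In particular $DG(x)\to1/\lambda(x^-)$ as $x$ decreases to $x^-$.

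\begin{proof}[Proof that Lemmas \ref{distortion} and \ref{ends} imply Theorem \ref{denjoy}]
We first show that, for an $R$-analytic pair of type $p/q$, every positive Jacobi field $u$ along the orbit of a point $x$ satisfies
\begin{equation}\label{rational}
|\log(u_q/u_0)|\le21R .
\end{equation}

Suppose that $x$ lies in an arc $I$, and let $J=[x,G(x)]$. Since $G$ commutes with $f^k$, Lemma \ref{distortion} gives
\[
|\log DG(f^k(x))-\log DG(x)|=|\log Df^k(G(x))-\log Df^k(x)|\le21R .
\]
Take $k=jq$. By Lemma \ref{ends}, $\log DG(f^k(x))$ has a limit $\le0$ as $j\to+\infty$ and a limit $\ge0$ as $j\to-\infty$. Therefore $|\log DG|\le21R$ on $I$, and so $\lambda(x^+)\ge e^{-21R}$. Moreover $Df^n(x)\le e^{21R}|f^n(J)|/|J|$, which is bounded in $n$. By $(\ast)$, the field $u$ is a multiple of $(Df^n(x))_n$. Thus $u_q/u_0=DG(x)$, and \eqref{rational} holds.

Suppose now that $G(x)=x$, and let $\lambda=\lambda(x)$. If $\lambda=1$, then $j\mapsto u_{jq}$ is affine and positive on $\Z$, hence constant. If $\lambda<1$, then $u_{jq}$ is a combination of $\lambda^j$ and $\lambda^{-j}$ with nonnegative coefficients, so $\lambda\le u_q/u_0\le1/\lambda$. In this case $x$ is an isolated fixed point of $G$, for otherwise \eqref{secant} would give a $q$-periodic positive Jacobi field and $\tau$ would equal $2$. So $x$ is the right endpoint of an arc, and $\lambda\ge e^{-21R}$. This proves \eqref{rational}.

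Assume that Theorem \ref{denjoy} fails for some $R$ and $q$. The rotation numbers of $R$-analytic pairs are bounded. So there are an integer $p$ prime to $q$, $R$-analytic pairs $(S^i,f_i)$ with rotation numbers $\alpha_i\ne p/q$ tending to $p/q$, and positive Jacobi fields $u^i$ along the orbits of points $x^i\in[0,1]$, such that $u^i_0=1$ and $|\log u^i_q|>22R$. Passing to a subsequence, and changing $x$ into $-x$ if necessary, we may assume that $\alpha_i>p/q$. Then $f_i^q-p>\id$. Along a further subsequence the pairs, the points and the fields converge. The limit pair has rotation number $p/q$ and satisfies $G\ge\id$, so it is of type $p/q$. The limit field is positive and contradicts \eqref{rational}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{distortion}]
Let $I=(x^-,x^+)$ be the arc that contains $J$, and write $x^\pm_n=f^n(x^\pm)$. Let $\cO_\pm$ and $\xi_\pm$ be given by Lemma \ref{ends} at $x^\pm$. For large $j$ we can choose radii $\rho^\pm(j)$ such that
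\begin{equation}\label{radii}
\rho^\pm(j)\to0,\qquad |G^{\pm j}(J)|/\rho^\pm(j)\to0,
\end{equation}
and such that $B(y,2\rho^\pm(j))\subset\cO_\pm$ for all $y\in G^{\pm j}(J)$. When $\cO_\pm$ is a disc, take $|G^{\pm j}(J)|^{1/2}$. When it is a sector, take a small fixed multiple of the distance from $G^{\pm j}(J)$ to $x^\pm$; then \eqref{radii} holds because $DG\to1$ at that end.

Let $N=jq$, with $j$ large. How large $j$ must be will not depend on the point $x\in J$, which we now fix. Put $x_n=f^n(x)$, $\rho_{\pm N}=\rho^\pm(j)$, and $\rho_n=1/(2R)$ for $|n|<N$. For $z$ in the polydisc
\[
\Delta=\prod_{|n|\le N}B(x_n,2\rho_n)
\]
define two more terms by
\[
z_{N+1}=\xi_+(z_N-jp)+jp,\qquad z_{-N-1}=\xi_-(z_{-N}+jp)-jp .
\]
For large $j$, they are at distance less than $1/R$ from $x_{N+1}$ and $x_{-N-1}$. We call $z\in\Delta$ a \emph{solution} if \eqref{EL} holds for $|n|\le N$. The orbits of the real points near $x$ are solutions. We need three facts about solutions.

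\smallskip
\emph{(a) If a solution has $\im z_n\ge0$ for all $|n|\le N$, with equality at one site, then it is real.}

Since $\xi_\pm$ is real at real points and $\re\xi_\pm'>0$, we also have $\im z_{\pm(N+1)}\ge0$. The sequence $\bar z$ is a solution too. By \eqref{linear},
\[
a_{n-1}\im z_{n-1}+a_n\im z_{n+1}=b_n\im z_n\qquad(|n|\le N),
\]
with $a_{n-1},a_n>0$. So a zero of $\im z$ at one site forces zeros at both neighbors.

\smallskip
\emph{(b) A real solution is a piece of an orbit of $f$.}

If $z_{-N}\ge x^-_{-N}$, then $z_{-N-1}=f^{-1}(z_{-N})$. A real solution is determined by two consecutive terms, so the claim follows.

Suppose that $z_{-N}<x^-_{-N}$. By Lemma \ref{ends}(iii), $z$ extends to a real solution of \eqref{EL} on $\Z$, with $|z_n-x_n|<1/R$ for all $n$ and $z_n-x^\pm_n\to0$ as $n\to\pm\infty$. Let
\[
y_*=\inf_{n\in\Z}f^{-n}(z_n),
\]
so that $x-1\le y_*<x^-$. Fix $y\in(y_*,x^-)$. For $n\le0$ the difference $x^-_n-f^n(y)$ is bounded below by a positive constant, because $G^{-1}\le\id$. For $n\ge0$ the same is true of $x^+_n-f^n(y)$, which exceeds $x^+_n-x^-_n$. Hence $f^{-n}(z_n)>y$ for large $|n|$, and the infimum is attained. The orbit of $y_*$ thus lies below $z$ and touches it, so it equals $z$. This contradicts $f^{-n}(z_n)>y$ for large $|n|$.

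\smallskip
\emph{(c) There are a domain $\cD\ni x_{-N}$ and a holomorphic family of solutions $z(\zeta)$, $\zeta\in\cD$, with $z_{-N}(\zeta)=\zeta$, whose image is closed in $\Delta$. For real $\zeta$ near $x_{-N}$ we have $z_n(\zeta)=f^{n+N}(\zeta)$.}

Consider the set of $\zeta$ for which some $z\in\Delta$ with $z_{-N}=\zeta$ satisfies \eqref{EL} for $-N\le n<N$. Since $\re S_{12}<0$, the function $S_1(z_n,\cdot)$ is injective with nonzero derivative on the disc $B(x_{n+1},1/R)$. So $z$ is unique, the set is open, and $z$ depends holomorphically on $\zeta$. Let $\cD$ be its component containing $x_{-N}$. The remaining equation, at the site $N$, holds for real $\zeta$ near $x_{-N}$, hence on all of $\cD$. If $\zeta_i\in\cD$ and $z(\zeta_i)$ converges to a point $z\in\Delta$, then $z$ is a solution. So $z_{-N}$ belongs to the open set above, and therefore to $\cD$. This proves (c).

\smallskip
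The iterates of $f$ are bi-Lipschitz, so (c) gives $z_n'(x_{-N})>0$ for all $|n|\le N$. In particular $f^k=z_k\circ z_0^{-1}$ is analytic near $x$ for $|k|\le N$.

Let $\varphi(t)=\frac12\log\frac{1+t}{1-t}$, defined on $\C$ minus the real half-lines $|t|\ge1$. When $\im t>0$ we have $\im\varphi(t)>0$, and $\im\varphi(t)<\pi/4$ if and only if $|t|<1$. Put
\[
\Sigma(\zeta)=\sum_{|n|\le N}\varphi\left(\frac{z_n(\zeta)-x_n}{\rho_n}\right),
\]
\[
\cU=\{\zeta\in\cD:\im z_n(\zeta)>0\text{ for all }|n|\le N,\ \im\Sigma(\zeta)<\pi/4\}.
\]
We claim that $\Sigma$ is a biholomorphism from the open set $\cU$ onto the strip $\Pi=\{0<\im w<\pi/4\}$.

Let $\zeta_i\in\cU$ be such that $\Sigma(\zeta_i)$ converges to a point $w\in\Pi\cup\R$. Each term of $\Sigma(\zeta_i)$ has imaginary part in $(0,\pi/4)$, so $|z_n(\zeta_i)-x_n|<\rho_n$. By (c), a subsequence of $\zeta_i$ converges to some $\zeta\in\cD$. By (a), there are two cases. In the first, $\im z_n(\zeta)>0$ for all $n$; then $\zeta\in\cU$ and $w\in\Pi$. In the second, $z(\zeta)$ is real. By (b), the numbers $z_n(\zeta)-x_n$ then all have the same sign. If one of them had modulus $\rho_n$, then $\re\Sigma(\zeta_i)$ would tend to $\pm\infty$. So none has, and $w=\Sigma(\zeta)$ is real. Moreover $w=0$ only if $\zeta=x_{-N}$.

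It follows that $\Sigma:\cU\to\Pi$ is proper. It therefore takes every value the same number of times, counted with multiplicity. It also follows that all the preimages of $it$ tend to $x_{-N}$ as $t$ decreases to $0$. Now $\Sigma$ is holomorphic near $x_{-N}$, with $\Sigma(x_{-N})=0$ and $\Sigma'(x_{-N})>0$, and the points of the upper half-plane near $x_{-N}$ belong to $\cU$. So for small $t>0$ the value $it$ is taken exactly once. The claim is proved.

Let $Z_n=z_n\circ\Sigma^{-1}$ on $\Pi$. We have $\im Z_n>0$. For $|t|<1$ and $\im t>0$ we have $\im\varphi(t)\ge\frac12\arctan(2\im t)$, so $\im Z_n(w)\to0$ as $\im w\to0$. By reflection, $Z_n$ extends holomorphically to $|\im w|<\pi/4$, and its Taylor coefficients $c_m$ at $0$ are real. For $\varrho<\pi/4$ and $m\ge1$,
\[
c_m\varrho^m=\frac2\pi\int_0^\pi\im Z_n(\varrho e^{i\theta})\sin m\theta\,d\theta .
\]
Since $|\sin2\theta|\le2\sin\theta$ on $[0,\pi]$, we get $|c_2|\varrho\le2c_1$. Letting $\varrho\to\pi/4$ gives
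\[
|Z_n''(0)|\le\frac{16}{\pi}Z_n'(0).
\]
For real $w$ near $0$ we have $Df^k(Z_0(w))=Z_k'(w)/Z_0'(w)$. Also $1/Z_0'(0)=\sum_{|n|\le N}Df^n(x)/\rho_n$, by the definition of $\Sigma$. Hence, for $|k|\le N$,
\[
|D\log Df^k(x)|\le\frac{32}{\pi}\sum_{|n|\le N}\frac{Df^n(x)}{\rho_n}.
\]
The radii do not depend on $x\in J$. Integrating over $J$ and using \eqref{length}, we bound the variation of $\log Df^k$ on $J$ by
\[
\frac{32}{\pi}\left(2R+\frac{|G^j(J)|}{\rho^+(j)}+\frac{|G^{-j}(J)|}{\rho^-(j)}\right).
\]
By \eqref{radii}, this tends to $64R/\pi<21R$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ends}]
We first reduce \eqref{EL} to a recurrence near a fixed point. Let $u$ be a positive Jacobi field along the orbit of $x^+$. For $0\le n\le q$, the sequences
\[
u_n\sum_{0\le m<n}\frac1{a_mu_mu_{m+1}}\qquad\text{and}\qquad u_n\sum_{n\le m<q}\frac1{a_mu_mu_{m+1}}
\]
are restrictions of Jacobi fields. The first vanishes at $0$, the second vanishes at $q$, and they are positive at the other sites. By the implicit function theorem, for small complex $s,s'$ there is a unique sequence $X_n(s,s')$, $0\le n\le q$, near the orbit of $x^+$, that solves \eqref{EL} for $0<n<q$ and has $X_0=x^+-s$ and $X_q=x^+-s'+p$. It is holomorphic in $(s,s')$ and real at real points. At the origin, $\partial_sX_1\le0$ and $\partial_{s'}X_1<0$.

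Put $A(s,s')=\sum_{0\le n<q}S(X_n,X_{n+1})$. Then $A_1=-S_1(X_0,X_1)$, $A_2=-S_2(X_{q-1},X_q)$, and $A_{12}(0,0)<0$. The solutions of \eqref{EL} near the orbit of $x^+$ correspond, through $z_{jq}=x^+-s_j+jp$, to the small solutions of
\begin{equation}\label{reduced}
A_2(s_{j-1},s_j)+A_1(s_j,s_{j+1})=0 .
\end{equation}
Write $v_j=s_j-s_{j+1}$, expand around $(s_j,s_j)$, and divide by $A_{12}(s_j,s_j)$. Equation \eqref{reduced} becomes
\begin{equation}\label{normal}
v_{j-1}-v_j=P(s_j)+Q(s_j,v_{j-1},v_j),\qquad Q=O(|v_{j-1}|^2+|v_j|^2),
\end{equation}
where $P$ and $Q$ are holomorphic and real at real points, and $P(0)=0$. Linearizing gives $2+P'(0)=\lambda+\lambda^{-1}$.

For small $s\ge0$ let $T_0(s)=x^+-G(x^+-s)$. This map is increasing and Lipschitz. Its orbits solve \eqref{reduced}, and they decrease strictly to $0$ when $s>0$. It is enough to extend $T_0$ to a holomorphic function $T$ on a disc (if $\lambda<1$) or a sector (if $\lambda=1$), in such a way that $T(s)\to0$ and $T'(s)\to\lambda$ as $s\to0$, and that the real orbits of $T$ solve \eqref{reduced} and tend monotonically to $0$. Indeed, the function
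\[
\xi(z)=X_1\big(x^+-z,T(x^+-z)\big)
\]
then has a derivative that tends to $-\partial_sX_1(0,0)-\lambda\,\partial_{s'}X_1(0,0)>0$ as $z\to x^+$. So (i), (ii) and (iii) hold when $\delta$ is small.

If $\lambda<1$, the origin is a hyperbolic fixed point of the analytic map $(s_{j-1},s_j)\mapsto(s_j,s_{j+1})$. Its local stable manifold is the graph of an analytic function $T$ with $T'(0)=\lambda$. This graph contains the points $(s,T_0(s))$ for small $s\ge0$, because their forward orbits stay near the origin.

From now on let $\lambda=1$, so that $P'(0)=0$. Suppose that $P\le0$ on a right neighborhood of $0$. Along an orbit of $T_0$, equation \eqref{normal} then gives $v_j\ge v_{j-1}(1-Cv_{j-1})$ for some constant $C$. This is impossible, since $v_j>0$ and $\sum v_j<\infty$. Hence
\[
P(s)=(1+k)c^2s^{1+2k}(1+O(s)),
\]
where $c>0$ and $2k$ is a positive integer.

Consider the sector $\cO'=\{0<|s|<\delta',\ |\arg s|<1/(2k)\}$. Let $\cV$ be the set of holomorphic functions $V$ on $\cO'$, real at real points, such that
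\[
\left|\frac{V(s)}{cs^{1+k}}-1\right|\le\frac1{10}.
\]
This set is convex, and it is compact for locally uniform convergence. For $V\in\cV$ put $T(s)=s-V(s)$. If $\delta'$ is small, then
\[
\log\frac{T(s)}{s}=-cs^k(1+\theta),\qquad|\theta|\le\frac15 .
\]
The real part of this expression is at most $-\frac12c|s|^k$. Since $\sin\frac14>\frac15$, its imaginary part has the sign opposite to that of $\arg s$ when $|\arg s|\ge1/(4k)$. So for small $\delta'$ we have $T(\cO')\subset\cO'$ and $|s|-|T(s)|\ge|V(s)|/5$. Put $s_j=T^j(s)$ and $v_j=V(s_j)$. Then $s_j\to0$ uniformly in $s$ and $V$, and
\[
\sum_{j\ge0}|v_j|\le5|s| .
\]

Define
\[
W(s)=\sum_{j\ge1}\big(P(s_j)+Q(s_j,v_{j-1},v_j)\big)(v_{j-1}+v_j).
\]
In the following estimates the constants depend only on $P$ and $Q$. The terms containing $Q$ add up to $O(|s|^{3+2k})$. Let $H$ be the primitive of $P$ that vanishes at $0$. Then
\[
P(s_j)(v_{j-1}+v_j)=H(s_{j-1})-H(s_{j+1})+O\big(|s|^{1+3k}(|v_{j-1}|+|v_j|)\big).
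\]
Summing over $j$ gives
\[
W(s)=H(s_0)+H(s_1)+O(|s|^{2+3k}+|s|^{3+2k})=c^2s^{2+2k}\big(1+O(|s|^{1/2})\big).
\]
So for small $\delta'$ the function $W$ has a square root in $\cV$. The map $V\mapsto\sqrt W$ is continuous, since each term of the series depends continuously on $V$ and the tails are uniformly small. By the Schauder--Tychonoff theorem it has a fixed point $V$. For this $V$,
\[
v_0^2-v_1^2=W(s)-W(T(s))=\big(P(s_1)+Q(s_1,v_0,v_1)\big)(v_0+v_1).
\]
The factor $v_0+v_1$ is not zero, because $V\in\cV$ and $s_1/s_0$ is close to $1$. Dividing by it, we see that the orbits of $T$ solve \eqref{normal}. By Cauchy's estimates, $T'(s)\to1$ as $s\to0$ in the sector of half the opening.

It remains to show that $T=T_0$ at small positive points. Write $T_1=T$, with $T_1(0)=0$. For $i=0,1$ and small $s,t\ge0$, put
\[
h_i(s)=-\int_0^sA_1(\sigma,T_i(\sigma))\,d\sigma,\qquad F_i(s,t)=A(s,t)-A(0,0)+h_i(s)-h_i(t).
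\]
By \eqref{reduced}, $h_i'(T_i(s))=A_2(s,T_i(s))$. So the Lipschitz function $F_i(s,T_i(s))$ has derivative zero almost everywhere, and it vanishes identically. Since $A_{12}<0$, the derivative
\[
\partial_sF_i(s,t)=A_1(s,t)-A_1(s,T_i(s))
\]
has the sign of $T_i(s)-t$. Hence $F_i(\cdot,t)$ is minimal at $T_i^{-1}(t)$, and $F_i\ge0$.

Let $h=h_1-h_0$. Then $h(s)-h(T_0(s))=F_1(s,T_0(s))\ge0$, and iterating gives $h(s)\ge h(0)=0$. Exchanging the roles of $T_0$ and $T_1$ gives $h\le0$. Thus $h_0=h_1$, so $A_1(s,T_0(s))=A_1(s,T_1(s))$. Since $A_{12}<0$, we conclude that $T_0=T_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arnaud1} M.-C. Arnaud, \emph{Three results on the regularity of the curves that are invariant by an exact symplectic twist map}, Publ. Math. Inst. Hautes \'Etudes Sci. 109 (2009), 1--17.

\bibitem{arnaud2} M.-C. Arnaud, \emph{A non-differentiable essential irrational invariant curve for a $C^1$ symplectic twist map}, J. Mod. Dyn. 5 (2011), 583--591.

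\bibitem{arnaud3} M.-C. Arnaud, \emph{Boundaries of instability zones for symplectic twist maps}, J. Inst. Math. Jussieu 13 (2014), 19--41.

\bibitem{AF} A. Avila and B. Fayad, \emph{Non-differentiable irrational curves for $C^1$ twist map}, arXiv:1909.13556.

\bibitem{bangert} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988), 1--56.

\bibitem{CF} C. Cuf\'i-Cabr\'e and E. Fontich, \emph{Differentiable invariant manifolds of nilpotent parabolic points}, arXiv:2010.02790.

\bibitem{FK} B. Fayad and R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{fontich} E. Fontich, \emph{Stable curves asymptotic to a degenerate fixed point}, Nonlinear Anal. 35 (1999), 711--733.

\bibitem{herman} M. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol. 1}, Ast\'erisque 103--104 (1983).

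\bibitem{KMW} D. Kong, J. E. Massetti and L. Wang, \emph{Quantitative persistence and regularity of invariant graphs for dissipative twist maps}, arXiv:2610.35068.

\bibitem{problems} S. Marmi and J.-C. Yoccoz, \emph{Some open problems related to small divisors}, in Dynamical Systems and Small Divisors (Cetraro, 1998), Lecture Notes in Math. 1784, Springer, 2002.

\bibitem{MS} W. de Melo and S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.

\bibitem{ushiki} S. Ushiki, \emph{Sur les liaisons-cols des syst\`emes dynamiques analytiques}, C. R. Acad. Sci. Paris 291 (1980), 447--449.

\bibitem{wang1} L. Wang, \emph{Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps}, arXiv:2611.16294.

\bibitem{wang2} L. Wang, \emph{Jacobi fields and Denjoy dynamics on Aubry--Mather sets}, arXiv:2612.10294.

\bibitem{yoccoz} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris 298 (1984), 141--144.

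\end{thebibliography}

\end{document}
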